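\documentclass[a4paper,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ind}{ind}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\CC}{\mathsf{C}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lab}{(E,\mathcal{L},\mathcal{B})}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

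\begin{document}

\title[Classification of labelled graph algebras]{$C^*$-algebras of labelled graphs -- classification in real rank zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the separable labelled graph $C^*$-algebras of real rank zero up to stable isomorphism, and the unital ones up to isomorphism. The ideal lattice is arbitrary, and finite and infinite subquotients may occur together. The invariant is a groupoid which is written down from the map whose kernel and cokernel are the $K$-groups. The result covers the crossed products of all aperiodic homeomorphisms of the Cantor set and the $C^*$-algebras of all aperiodic shift spaces.

We deduce it from a theorem which does not mention graphs: the separable stable $C^*$-algebras of complexity rank at most one, and the $*$-homomorphisms between them, are classified by projections and homotopy classes of partial isometries.
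\end{abstract}

\maketitle

\section{Introduction}

Our aim is to turn the $K$-theory formula for the $C^*$-algebra of a labelled space into a classification theorem. Bates, Carlsen and Pask showed in \cite{BCP} that the $K$-groups of $C^*\lab$ are the kernel and cokernel of an explicit map between groups of integer valued functions. We keep such a map, together with the order and the supports of the functions, in the form of a groupoid (Definition~\ref{def:inv}). We prove that this groupoid is a complete invariant for the separable labelled graph algebras of real rank zero (Theorem~\ref{thm:main}).

The proof has three parts. First we classify all separable $C^*$-algebras of complexity rank at most one, a class introduced by Willett and Yu \cite{WY}, by their groupoids of projections (Theorems~\ref{thm:maps} and~\ref{thm:class}). Next we show that the stabilisation of a labelled graph algebra lies in this class exactly when it has real rank zero, and that this happens exactly when Condition (K) holds (Theorem~\ref{thm:K}). Finally we compute the groupoid of projections (Theorem~\ref{thm:formula}).

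Nothing is assumed about ideals, and the algebras need not be stably finite, purely infinite or $\mathcal Z$-stable. Real rank zero is essential to the method, and we do not classify the algebras for which Condition (K) fails. For non-unital algebras we treat only stable isomorphism.

Labelled graph algebras were introduced in \cite{BP}. They include graph algebras, ultragraph algebras, Exel-Laca algebras, the algebras of shift spaces, and crossed products of Cantor systems. Classification by $K$-theory has been achieved for several parts of this class, by different methods. On the finite side there are Elliott's theorems for AF algebras and for A$\T$ algebras of real rank zero \cite{E1,E2}. These apply to minimal Cantor systems \cite{P,GPS} and to some non-minimal ones \cite{BNS,H}. For graph algebras, work of R{\o}rdam \cite{R1} and Restorff \cite{Res} led to the classification of all unital graph algebras, of any real rank, by Eilers, Restorff, Ruiz and S{\o}rensen \cite{ERRS}. Non-unital graph algebras with one non-trivial ideal are treated in \cite{ET}. Separable nuclear $\mathcal O_\infty$-stable algebras are classified by ideal-related $KK$-theory (see \cite{G2}). From this Bentmann and Meyer \cite{BM} classified the purely infinite graph algebras with finitely many ideals by $K$-groups together with an obstruction class; the way in which the morphisms of our groupoid fit together plays the part of that class. Recent work on general graph algebras and subshift algebras has concerned their nuclear dimension \cite{EFS,W}. We know of no earlier classification of the crossed products of aperiodic Cantor systems, or of the algebras of complexity rank one.

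Roughly speaking, an algebra of complexity rank one is glued from two finite-dimensional algebras along an interval. A $*$-homomorphism out of it should therefore depend only on projections and on paths of partial isometries, and this is what we prove. The uniqueness argument descends from the Rokhlin stability arguments of \cite{R1,EK}. To deal with periodic points we adapt the rotation technique of Berg \cite{Be}, which was used to produce Rokhlin towers in \cite{BKRS,Kis}.

Section~\ref{sec:bg} fixes notation and defines the invariants. In Section~\ref{sec:cr} we learn to cut projections in an algebra of complexity rank one, and in Section~\ref{sec:class} we classify these algebras. Section~\ref{sec:lga} places labelled graph algebras among them. Section~\ref{sec:K} contains the formula for the invariant and the main theorem, and Section~\ref{sec:ex} gives examples.

\section{Labelled spaces and groupoids of projections}\label{sec:bg}

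\subsection*{Labelled spaces}

We refer to \cite[Section 2]{BCP} for labelled spaces and their $C^*$-algebras. Our labelled spaces $\lab$ are weakly left-resolving and normal, and both $\mathcal B$ and the alphabet are countable. We use them through the following model.

A \emph{system} $(X,\sigma)$ consists of a second countable, totally disconnected, locally compact Hausdorff space $X$ and a local homeomorphism $\sigma$ from an open set $\dom\sigma\subseteq X$ into $X$. We write $C^*(X,\sigma)$ for the $C^*$-algebra of the Deaconu-Renault groupoid $\{(x,i-j,y):\sigma^ix=\sigma^jy\}$. By \cite{BCM}, $C^*\lab\cong C^*(X,\sigma)$, where $\sigma$ is the shift on the tight spectrum $X$ of the labelled space. We call this \emph{the system of} $\lab$. All our results are proved for arbitrary systems.

The algebra $C^*(X,\sigma)$ is generated by the projections $1_V$, for $V\subseteq X$ compact open, and the partial isometries $s_V=1_{\{(x,1,\sigma x):x\in V\}}$, for $V\subseteq\dom\sigma$ compact open with $\sigma|_V$ injective. The gauge action is given by $\gamma_\lambda(1_V)=1_V$ and $\gamma_\lambda(s_V)=\lambda s_V$. The \emph{orbit} of $x$ is the set of $y$ with $\sigma^ix=\sigma^jy$ for some $i,j\ge0$. An open union of orbits $U$ gives a system $(U,\sigma)$, and $C^*(U,\sigma)$ is an ideal of $C^*(X,\sigma)$ which meets $C_0(X)$ in $C_0(U)$.

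\begin{definition}[cf.\ \cite{CK}]
A system satisfies \emph{Condition (K)} if no periodic point is isolated in its orbit.
\end{definition}

For $k\in C_c(\dom\sigma,\Z)$ put $\sigma_*k(y)=\sum_{\sigma x=y}k(x)$. By \cite[Section 10]{K2}, $C^*(X,\sigma)$ is the Cuntz-Pimsner algebra of a correspondence over $C_0(X)$. As in \cite[Section 4]{BCP}, its $K$-theory comes from the Toeplitz extension of \cite[Section 8]{K1}:
\begin{equation}\label{eq:toep}
0\to J\to\mathcal T\to C^*(X,\sigma)\to0 .
\end{equation}
Here $C_0(X)\subseteq\mathcal T$ and $K_1(J)=K_1(\mathcal T)=0$, and the map $K_0(J)\to K_0(\mathcal T)$ is
\[
1-\sigma_*:C_c(\dom\sigma,\Z)\to C_c(X,\Z).
\]
All of this is natural for the inclusions of open unions of orbits.

\subsection*{The invariants}

An \emph{additive groupoid} is a groupoid with a functorial operation $\oplus$ which makes both the objects and the morphisms into commutative monoids. An \emph{additive functor} preserves these monoid structures. An \emph{isomorphism} of additive functors is a natural isomorphism $\eta$ with $\eta_{p\oplus q}=\eta_p\oplus\eta_q$. Two additive groupoids are \emph{equivalent} if they are equivalent as symmetric monoidal categories, the symmetries being identities.

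\begin{definition}\label{def:inv}
For $f\in C_c(X,\Z)$ let $U_f$ be the union of the orbits which meet the support of $f$. The additive groupoid $\Pi(X,\sigma)$ has as objects the non-negative functions in $C_c(X,\Z)$. There are no morphisms from $f$ to $g$ unless $U_f=U_g$, and in that case the morphisms are the functions
\[
k\in C_c(U_f\cap\dom\sigma,\Z)\quad\text{with}\quad(1-\sigma_*)k=f-g .
\]
Both composition and $\oplus$ are given by addition.
\end{definition}

\begin{definition}
Let $A$ be a $C^*$-algebra. The objects of $\Pi(A)$ are the finite unordered formal sums $p_1\oplus\dots\oplus p_m$ of projections of $A$, where the projection $0$ is identified with the empty sum. A morphism from $\bigoplus p_i$ to $\bigoplus q_j$ is a homotopy class $[v]$ of matrices over $A$ with $v^*v=\diag(p_i)$ and $vv^*=\diag(q_j)$.
\end{definition}

Different orderings are identified by permutation matrices. This is unambiguous, because a permutation of equal summands is homotopic to the identity. So $\Pi(A)$ is an additive groupoid, and a $*$-homomorphism $\phi$ induces an additive functor $\Pi\phi$. Since the objects form a free commutative monoid, every symmetric monoidal functor from $\Pi(A)$ to an additive groupoid is isomorphic to the additive functor with the same values on single projections. Thus $\Pi(A)$ and $\Pi(B)$ are equivalent if and only if there are additive functors $F,G$ between them with $GF\cong\mathrm{id}$ and $FG\cong\mathrm{id}$.

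If $A$ is stable, the isomorphism classes of objects form the Murray-von Neumann monoid $V(A)$. Moreover any sum can be made orthogonal, so $\Pi(A)$ is generated under composition, inversion and $\oplus$ by
\begin{equation}\label{eq:gens}
[v]:v^*v\to vv^*\quad(v\in A),\qquad [(p\ \,q)]:p\oplus q\to p+q\quad(pq=0).
\end{equation}
We use the second kind of morphism to identify $p\oplus q$ with $p+q$.

\subsection*{Results which we use}

We write $B_\infty=\ell^\infty(B)/c_0(B)$ and regard $B$ as a subalgebra of it. Real rank zero passes to $B_\infty$, matrix algebras, stabilisations, hereditary subalgebras and quotients \cite{BrP}. Beyond standard facts about finite-dimensional and AF algebras, we need the following.

\begin{itemize}
\item[(F1)] In a unital $C^*$-algebra of real rank zero, every unitary homotopic to $1$ is a limit of unitaries with finite spectrum \cite{L1}. It is therefore joined to $1$ by a $4$-Lipschitz path defined on $[0,1]$.
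\item[(F2)] If the $\EE_n$ are finite-dimensional, then two commuting self-adjoint elements of $\prod\EE_n/\bigoplus\EE_n$ lift to commuting self-adjoint elements of $\prod\EE_n$. This is Lin's theorem on almost commuting matrices \cite{L2}.
\item[(F3)] Call $A$ \emph{separative} if $2a=a+b=2b$ implies $a=b$ in $V(A)$. In that case $a+c=b+c$, with $c\le na$ and $c\le nb$ for some $n$, implies $a=b$ \cite[Lemma 2.1]{AGOP}. If $A$ is unital, separative and of real rank zero, then $U(A)/U_0(A)\to K_1(A)$ is bijective \cite[Theorem 3.1]{AGOR}.
\end{itemize}

\subsection*{Sequences}

For an additive groupoid $\mathcal P$, let $\mathcal P^\infty$ consist of the sequences of objects and of morphisms, two sequences being identified if they eventually agree. It contains $\mathcal P$ as the constant sequences. Additive functors into $\mathcal P$ are \emph{locally isomorphic} if they are isomorphic as functors into $\mathcal P^\infty$. This relation is preserved by composition with additive functors on either side.

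Represent each projection of $B_\infty$ by a sequence of projections, constant for those in $B$. A partial isometry between sums of projections then lifts to partial isometries between their representatives, for large $n$. Two lifts are eventually homotopic, since partial isometries with the same source and range at distance less than $2$ are homotopic. We obtain a full additive functor
\[
\Lambda:\Pi(B_\infty)\to\Pi(B)^\infty .
\]
Changing the representatives changes $\Lambda$ by a canonical isomorphism, which we suppress. If $B$ has real rank zero, then $\Lambda$ is faithful by (F1).

We say that $\phi:A\to B_\infty$ \emph{realises} an additive functor $F:\Pi(A)\to\Pi(B)$ if $\Lambda\circ\Pi\phi\cong F$. This property survives passing to a subsequence of $\phi$ and conjugating by a sequence of unitaries in $M(B)$. A $*$-homomorphism $\phi:A\to B$ realises $F$ precisely when $\Pi\phi$ is locally isomorphic to $F$.

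\section{$C^*$-algebras of complexity rank one}\label{sec:cr}

\begin{definition}\label{def:cr}
A $C^*$-algebra $A$ has \emph{complexity rank at most one} if for every finite $S\subseteq A$ and $\eps>0$ there are finite-dimensional $C^*$-subalgebras $\CC,\DD$ and $\EE\subseteq\CC\cap\DD$ with a common unit $e$, and $h\in\EE$ with $0\le h\le e$, such that for all $a\in S$ the numbers
\begin{gather*}
\|eae-a\|,\qquad\|ha-ah\|,\\
\dist(ha,\CC),\qquad\dist((e-h)a,\DD),\qquad\dist(h(e-h)a,\EE)
\end{gather*}
are less than $\eps$.
\end{definition}

For unital $A$ this is, up to a perturbation, the notion studied in \cite{WY,JW}; we use only the definition above. The property clearly passes to $M_n(A)$ and $A\otimes\Kk$.

For the rest of this section $A$ is separable and has complexity rank at most one. Applying the definition to increasing finite sets with dense union, and to $\eps=1/n$, gives $\CC_n,\DD_n,\EE_n,e_n,h_n$. From now on $\CC,\DD,\EE$ denote the images of $\prod\CC_n$, $\prod\DD_n$, $\prod\EE_n$ in $A_\infty$, and $e=(e_n)$, $h=(h_n)$. Then $e$ acts as a unit on $A$, and $h$ commutes with $A$. Functions of $h$ are computed in $\EE$. Approximating $f\in C[0,1]$ by polynomials gives
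\begin{equation}\label{eq:fh}
f(h)A\subseteq
\begin{cases}
\CC&\text{if }f(0)=0,\\
\DD&\text{if }f(1)=0,\\
\EE&\text{if }f(0)=f(1)=0.
\end{cases}
\end{equation}

By an \emph{interval} we mean $I=(s,t)$ with $0<s<t<1$. Let $f_I$ be $0$ on $[0,s]$, $1$ on $[t,1]$ and affine in between. Let $\EE_I$ be the closed span of the elements $g(h)xg'(h)$ with $x\in\EE$ and $g,g'\in C_0(I)$. By \eqref{eq:fh}, $\EE_I$ is stable under multiplication by $A$ on either side, and it contains $g(h)A$ for $g\in C_0(I)$.

\begin{definition}
A \emph{cut} of a projection $p\in A$ in the interval $I$ is a projection $p'\le p$ in $A_\infty$ such that $p'-f_I(h)p\in\EE_I$.
\end{definition}

\begin{lemma}\label{lem:rr0}
The algebra $A$ has real rank zero, and every projection of $A$ has a cut in every interval.
\end{lemma}

\begin{proof}
Let $a\in A$ be self-adjoint and $I=(s,t)$. Choose a real $g\in C_0(0,1)$ which is $1$ on $I$. By (F2), the elements $g(h)a$ and $h$ of $\EE$ lift to commuting self-adjoint elements $b_n,h_n'$ of $\EE_n$, and we may assume that $0\le h_n'\le e_n$. Let $P_n$ be the spectral projection of $h_n'$ for $[\frac{s+t}2,1]$ and put $P=(P_n)$. With $g_1=\min(f_I,1-f_I)^{1/2}$ we have
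\[
x:=P-f_I(h)=g_1(h)(2P-e)g_1(h)\in\EE_I .
\]
Since $x$ commutes with $g(h)a$ and $xg(h)=x=g(h)x$, it commutes with $a$. Hence so does $P$. If $a$ is a projection, then $aP$ is a cut.

In general $aP\in P\CC P$ and $a(e-P)\in(e-P)\DD(e-P)$ by \eqref{eq:fh}. So $a$ is a limit of self-adjoint elements of the finite-dimensional algebras $P_n\CC_nP_n\oplus(e_n-P_n)\DD_n(e_n-P_n)$.
\end{proof}

\begin{lemma}\label{lem:cuts}
Let $p'$ be a cut of $p$ in $I$.
\begin{itemize}
\item[(i)] If $v\in A$ and $v^*v=p$, then $vp'v^*$ is a cut of $vv^*$ in $I$, and $vp'-f_I(h)v\in\EE_I$. In particular $vp'\in\CC$ and $v(p-p')\in\DD$.
\item[(ii)] If $q'$ is a cut of $q$ in $I$ and $pq=0$, then $p'+q'$ is a cut of $p+q$ in $I$.
\item[(iii)] If $p''$ is a cut of $p$ in an interval $I'$ lying to the left of $I$, then $p'\le p''$, and $p''-p'\in\EE_{I''}$ for any interval $I''\supseteq I\cup I'$.
\end{itemize}
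\end{lemma}

\begin{proof}
Parts (i) and (ii) hold because $A$ commutes with $h$ and multiplies $\EE_I$ into itself. For (iii), $f_{I'}(h)p'=p'$ and $\EE_{I'}p'=0$, so $p''p'=p'$. Also $f_{I'}-f_I\in C_0(I'')$.
\end{proof}

\begin{proposition}\label{prop:sep}
The algebra $A$ is separative.
\end{proposition}

\begin{proof}
We may assume that $A$ is stable. Let $p,q\in A$ be projections with $p\oplus p\sim p\oplus q\sim q\oplus q$. Choose disjoint intervals $I_0,\dots,I_{10}$ from left to right, and cuts $p_i$ of $p$ and $q_i$ of $q$ in $I_i$. For a projection $x$ over $\EE$ let $[x]$ be its class in $\prod K_0(\EE_n)/\bigoplus K_0(\EE_n)$, and similarly for $\CC$ and $\DD$. In each of these algebras, projections with the same class are equivalent. For $i\le j$ put
\[
p(i,j)=[p_i-p_j],\qquad q(i,j)=[q_i-q_j],\qquad m(i,j)=p(i,j)+q(i,j),
\]
computed over $\EE$.

We apply Lemma~\ref{lem:cuts} in $M_2(A)$. The first equivalence carries $p_i\oplus p_i$ to a cut $c_i$ of $p\oplus q$, and $c_i$ lies between $r_{i+1}$ and $r_{i-1}$, where $r_i=p_i\oplus q_i$. For $1\le i\le9$ put $\partial_i=[c_i-r_{10}]-m(i,10)$. Then $\pm\partial_i\le m(i-1,i+1)$. Over $\EE$ we have $[c_i-c_j]=2p(i,j)$, so
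\begin{align}
\partial_i-\partial_j&=p(i,j)-q(i,j)&&(i\le j),\label{eq:s1}\\
m(i+1,j-1)&\le2p(i,j),\quad m(i+1,j-1)\le2q(i,j)&&(i+2\le j),\label{eq:s2}
\end{align}
where the last inequality comes in the same way from the second equivalence. Also $[c_9]=2[p_9]$ over $\CC$, and $[p\oplus q-c_9]=2[p-p_9]$ over $\DD$. This says that
\begin{equation}\label{eq:s3}
[p_9]-[q_9]=\partial_9\ \text{ over }\CC,\qquad[q-q_9]-[p-p_9]=\partial_9\ \text{ over }\DD .
\end{equation}

We claim that $-p(1,9)\le\partial_9\le q(1,9)$. For large $n$, the finitely many relations over $\EE$ listed above hold in $K_0(\EE_n)$. Suppose that $\partial_9>q(1,9)$ in some coordinate of this group, and work in that coordinate. By \eqref{eq:s1},
\[
p(i,9)+q(1,i)<\partial_i\le m(i-1,i+1).
\]
By \eqref{eq:s2} it follows that $m(2,8)<3m(i-1,i+1)$ for $i=3,5,7$. Adding these inequalities gives $3m(2,8)<3m(2,8)$, which is absurd. The other bound is proved in the same way.

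By the claim there are projections $x\le p_1-p_9$ and $y\le q_1-q_9$ in $\EE$ with $[y]-[x]=\partial_9$. By \eqref{eq:s3}, $p_9+x\sim q_9+y$ in $\CC$ and $p-p_9-x\sim q-q_9-y$ in $\DD$. So $p\sim q$ in $A_\infty$, and hence in $A$.
\end{proof}

\begin{corollary}\label{cor:pi}
Let $p$ be an object of $\Pi(A)$, and let $I$ be the ideal generated by its summands. Then the natural map $\Aut(p)\to K_1(I)$ is bijective. An object $q$ is isomorphic to $p$ if and only if it generates $I$ and $[q]=[p]$ in $K_0(I)$.
\end{corollary}

\begin{proof}
The corner defined by $p$ is separative, has real rank zero and is Morita equivalent to $I$, so the first statement follows from (F3). If $[p]=[q]$ in $K_0(I)$, then $p\oplus r\sim q\oplus r$ for a projection $r$ over $I$, as $I$ has an approximate unit of projections. If both $p$ and $q$ generate $I$, then (F3) cancels $r$. The converse is clear.
\end{proof}

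\section{Classification}\label{sec:class}

\begin{lemma}\label{lem:fd}
Let $C$ be a finite-dimensional $C^*$-algebra, let $c_1,\dots,c_k$ be minimal projections, one from each simple summand, and let $Q$ be a $C^*$-algebra.
\begin{itemize}
\item[(i)] If $F,G:\Pi(C)\to\mathcal P$ are additive functors, then any choice of morphisms $F(c_i)\to G(c_i)$ extends uniquely to an isomorphism $F\to G$.
\item[(ii)] If $Q$ is stable, every additive functor $F:\Pi(C)\to\Pi(Q)$ is isomorphic to $\Pi\phi$ for some $\phi:C\to Q$.
\item[(iii)] Let $\phi,\psi:C\to Q$ be $*$-homomorphisms and $\eta:\Pi\phi\to\Pi\psi$ an isomorphism. There is a partial isometry $w$ from $\phi(1)$ to $\psi(1)$ with $w\phi(c)=\psi(c)w$ for $c\in C$, and $[w\phi(p)]=\eta_p$ for all projections $p\in C$. We say that $w$ \emph{implements} $\eta$. If $Q$ has real rank zero, any two partial isometries implementing $\eta$ are joined by a $4$-Lipschitz path of such partial isometries.
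\end{itemize}
\end{lemma}

\begin{proof}
Unitary groups of finite-dimensional algebras are connected. So each object of $\Pi(C)$ is isomorphic to exactly one sum of the $c_i$, by exactly one morphism. This gives (i). For (ii), use stability to find $\phi$ with $\phi(c_i)\cong F(c_i)$ for all $i$, and apply (i).

For (iii), take matrix units $e^i_{jl}$ with $e^i_{11}=c_i$. The partial isometries $w$ from $\phi(1)$ to $\psi(1)$ which intertwine $\phi$ and $\psi$ correspond isometrically to the families of partial isometries $w_i$ from $\phi(c_i)$ to $\psi(c_i)$, by $w=\sum_{i,j}\psi(e^i_{j1})w_i\phi(e^i_{1j})$. For any such $w$, the family $[w\phi(p)]$ is an isomorphism $\Pi\phi\to\Pi\psi$. By (i) it equals $\eta$ exactly when $[w_i]=\eta_{c_i}$ for all $i$. The last statement now follows from (F1).
\end{proof}

In the next three results, $A$ and $B$ are separable and stable, $A$ has complexity rank at most one, and $B$ has real rank zero. We keep the notation of Section~\ref{sec:cr} for $A$.

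\begin{proposition}\label{prop:uniq}
Suppose that $\phi,\psi:A\to B_\infty$ realise the same functor. Then there are unitaries $U_n\in M(B)_\infty$ with $U_n\phi(a)U_n^*\to\psi(a)$ for all $a\in A$.
\end{proposition}

\begin{proof}
Put $Q=B_\infty$. Since $\Lambda$ is full and faithful, there is an isomorphism $\eta:\Pi\phi\to\Pi\psi$. Choose partial isometries implementing $\eta$ on $\DD_n$ and on $\CC_n$. Both implement $\eta$ on $\EE_n$. By Lemma~\ref{lem:fd}(iii) there is a $12$-Lipschitz path $w_n(t)$, $0\le t\le1$, of partial isometries implementing $\eta$ on $\EE_n$, which equals the first for $t\le\frac13$ and the second for $t\ge\frac23$. Write $h_n=\sum_tt\chi_{n,t}$, where the $\chi_{n,t}\in\EE_n$ are the spectral projections, with sum $e_n$. Put
\[
W_n=\sum_tw_n(t)\phi(\chi_{n,t}).
\]
This is a partial isometry from $\phi(e_n)$ to $\psi(e_n)$ which intertwines $\phi(h_n)$ and $\psi(h_n)$.

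Extend $\phi$ and $\psi$ to maps $A_\infty\to Q_\infty$, and let $W=(W_n)$ and $w(t)=(w_n(t))$. Fix a contraction $a\in A$ and put $R=W\phi(a)-\psi(a)W$. Let $f:[0,1]\to[0,1]$ be continuous and supported in a closed interval of length $\delta<\frac13$, and let $t$ be a point of that interval. Then
\[
\|(W-w(t))\phi(f(h))\|\le12\delta .
\]
Moreover $w(t)\phi(f(h)a)=\psi(f(h)a)w(t)$. Indeed, if the interval contains $0$, then $f(h)a\in\DD$ and $t\le\frac13$; if it contains $1$, then $f(h)a\in\CC$ and $t\ge\frac23$; and otherwise $f(h)a\in\EE$. It follows that $\|R\phi(f(h))\|\le24\delta$.

Take a partition of unity $(f_i)$ by such functions with $f_if_j=0$ for $|i-j|\ge2$. Since $R\phi(f_i(h))=\psi(f_i(h))R$, the terms $R\phi(f_i(h))$ with $i$ of a given parity have orthogonal sources and orthogonal ranges. Hence $\|R\|\le48\delta$, and so $R=0$.

Thus $W_n\phi(a)W_n^*\to\psi(a)$. Each $W_n$ lifts to a sequence of partial isometries in $B$, and these extend to unitaries in $M(B)$ because $B$ is stable. The resulting unitaries $U_n$ are as required, since $\phi(e_nae_n)\to\phi(a)$.
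\end{proof}

\begin{proposition}\label{prop:exist}
Every additive functor $F:\Pi(A)\to\Pi(B)$ is realised by a $*$-homomorphism $\phi:A\to B_\infty$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:fd}(ii) there are $*$-homomorphisms $\phi^\CC_n:\CC_n\to B$ and $\phi^\DD_n:\DD_n\to B$, with isomorphisms $\eta^{\CC,n}$ and $\eta^{\DD,n}$ from the functors they induce to the restrictions of $F$. On $\EE_n$ the isomorphism $(\eta^{\DD,n})^{-1}\eta^{\CC,n}$ is implemented by some $w$. Replace $\phi_n^\DD$ by $w^*\phi^\DD_n(\cdot)w$ and transport $\eta^{\DD,n}$ along $w$. Then the two $*$-homomorphisms agree on $\EE_n$, and so do the two isomorphisms.

Passing to sequences gives $\phi^\CC:\CC\to B_\infty$ and $\phi^\DD:\DD\to B_\infty$, which agree on $\EE$. Let $\widetilde F:\Pi(A_\infty)\to\Pi(B)^\infty$ be $\Lambda$ followed by termwise application of $F$; it extends $F$. Projections and partial isometries over $\CC$ lift to the $\CC_n$, and similarly for $\DD$ and $\EE$. So we also get isomorphisms
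\[
\eta^\CC:\Lambda\circ\Pi\phi^\CC\to\widetilde F|_{\Pi(\CC)},\qquad\eta^\DD:\Lambda\circ\Pi\phi^\DD\to\widetilde F|_{\Pi(\DD)},
\]
which agree on the projections of $\EE$.

Put $k=e-h$ and define $\phi(a)=\phi^\CC(ha)+\phi^\DD(ka)$ for $a\in A$. Since $h^{1/2}$ and $h^{1/2}kb$ lie in $\EE$ for $b\in A$,
\[
\phi^\CC(ha)\phi^\DD(kb)=\phi^\CC(h^{1/2}a)\phi^\DD(h^{1/2}kb)=\phi^\CC(hkab).
\]
Similarly $\phi^\DD(ka)\phi^\CC(hb)=\phi^\DD(hkab)$. Adding the other two products gives $\phi(a)\phi(b)=\phi(ab)$, so $\phi$ is a $*$-homomorphism. By \eqref{eq:fh},
\begin{equation}\label{eq:split}
\phi(a)=\phi^\CC(y)+\phi^\DD(a-y)\quad\text{whenever }y-f_I(h)a\in\EE\text{ for some interval }I .
\end{equation}

Let $p\in A$ be a projection and let $p'$ be a cut of $p$. By \eqref{eq:split}, $\phi(p)$ is the sum of the projections $\phi^\CC(p')$ and $\phi^\DD(p-p')$, which are therefore orthogonal. Define
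\[
\eta_p=\eta^\CC_{p'}\oplus\eta^\DD_{p-p'}:\Lambda(\phi(p))\to F(p).
\]
If $p''$ is a cut in an interval further to the left, then $p''-p'$ is a projection in $\EE$ by Lemma~\ref{lem:cuts}(iii). So both cuts give the morphism $\eta^\CC_{p'}\oplus\eta^\CC_{p''-p'}\oplus\eta^\DD_{p-p''}$. Any two cuts can be compared in this way with a third one near $0$. Hence $\eta_p$ does not depend on the cut.

Extend $\eta$ additively. It remains to check naturality on the generators \eqref{eq:gens}. Let $v$ be a partial isometry from $p$ to $q$, and use the cuts $p'$ and $vp'v^*$. Under our identifications $[v]=[vp']\oplus[v(p-p')]$, and by \eqref{eq:split} and Lemma~\ref{lem:cuts}(i),
\[
[\phi(v)]=[\phi^\CC(vp')]\oplus[\phi^\DD(v(p-p'))].
\]
So naturality for $[v]$ follows from that of $\eta^\CC$ and $\eta^\DD$. If $pq=0$, choose cuts of $p$ and $q$ in the same interval. Their sum is a cut of $p+q$, so $\eta_{p+q}=\eta_p\oplus\eta_q$.
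\end{proof}

\begin{theorem}\label{thm:maps}
Let $A$ and $B$ be separable and stable, with $A$ of complexity rank at most one and $B$ of real rank zero. Then $\phi\mapsto\Pi\phi$ induces a bijection from the approximate unitary equivalence classes of $*$-homomorphisms $A\to B$ onto the local isomorphism classes of additive functors $\Pi(A)\to\Pi(B)$.
\end{theorem}

\begin{proof}
If $\Ad u_n\circ\phi\to\psi$, with unitaries $u_n\in M(B)$, then the partial isometries $(u_n\phi(p))_n$ define a local isomorphism. So the map is well defined, and it is injective by Proposition~\ref{prop:uniq}.

For surjectivity we use reparametrisation, as in \cite[Section 4]{G1}. Given $F$, let $\phi=(\phi_n):A\to B_\infty$ realise it. Any two subsequences of $\phi$ realise $F$, so Proposition~\ref{prop:uniq} applies to them. Consequently, for each finite $S\subseteq A$ and $\eps>0$, any two maps $\phi_n$ and $\phi_m$ with $n,m$ large enough agree on $S$ to within $\eps$ after conjugation by a unitary of $M(B)$; otherwise the failures would form two subsequences contradicting the proposition. We can therefore choose indices $n_j\to\infty$ and unitaries $u_j$ such that $\Ad u_j\circ\phi_{n_j}$ is Cauchy on a dense subset of $A$. Its limit defines a $*$-homomorphism $A\to B$ which realises $F$.
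\end{proof}

\begin{theorem}\label{thm:class}
Let $A$ and $B$ be separable $C^*$-algebras whose stabilisations have complexity rank at most one. Then $A\otimes\Kk\cong B\otimes\Kk$ if and only if $\Pi(A\otimes\Kk)$ and $\Pi(B\otimes\Kk)$ are equivalent. If $A$ and $B$ are unital, then $A\cong B$ if and only if there is an equivalence taking the class of $1_A$ in $V(A)$ to that of $1_B$.
\end{theorem}

\begin{proof}
Necessity is clear. Let $F$ and $G$ be additive functors with $GF\cong\mathrm{id}$ and $FG\cong\mathrm{id}$. Both algebras have real rank zero by Lemma~\ref{lem:rr0}. By Theorem~\ref{thm:maps}, $F$ and $G$ are realised by $*$-homomorphisms $\phi$ and $\psi$ between the stabilisations, and $\psi\phi$ and $\phi\psi$ are approximately inner. Elliott's intertwining argument \cite[Corollary 2.3.4]{R2} gives an isomorphism $\theta$ approximately unitarily equivalent to $\phi$. It induces the same map $V(A)\to V(B)$ as $F$. In the unital case, $\theta(1_A\otimes e_{00})\sim1_B\otimes e_{00}$, so the corresponding corners are isomorphic.
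\end{proof}

\section{Labelled graph algebras as algebras of complexity rank one}\label{sec:lga}

The main step is to show that, under Condition (K), each gauge automorphism is approximately implemented by gauge invariant unitaries. Away from periodic points, diagonal unitaries suffice. Near a periodic point, we use the following lemma to pass the unwanted phase to nearby points of the same orbit.

\begin{lemma}\label{lem:berg}
Let $M\ge2$ and $\omega=e^{2\pi i/M}$, and put $\Delta=\diag(1,\omega,\dots,\omega^M)$ and $\Gamma_\theta=\diag(e^{i\theta},1,\dots,1)$. There is a continuous path of unitaries $\zeta_\theta$, $0\le\theta\le2\pi$, on $\mathbb C^{M+1}$ with $\zeta_0=1$ and
\[
\|\zeta_\theta\Delta\zeta_\theta^*-\Gamma_\theta\Delta\|\le4\pi/M .
\]
\end{lemma}

\begin{proof}
Number the coordinates $0,\dots,M$ and put $\theta_k=2\pi k/M$. On $[\theta_k,\theta_{k+1}]$ let $\zeta_\theta=R_\theta\zeta_{\theta_k}$, where $R_\theta$ acts only on the coordinates $0$ and $k+1$ and runs from $1$ to their transposition. By induction,
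\[
\zeta_{\theta_k}\Delta\zeta_{\theta_k}^*=\diag(\omega^k,1,\omega,\dots,\omega^{k-1},\omega^{k+1},\dots,\omega^M).
\]
On the coordinates $0$ and $k+1$, both $\zeta_\theta\Delta\zeta_\theta^*$ and $\Gamma_\theta\Delta$ are within $2\pi/M$ of the scalar $\omega^{k+1}$. On the others they are diagonal and differ by at most $2\pi/M$.
\end{proof}

\begin{proposition}\label{prop:inner}
Suppose that $(X,\sigma)$ satisfies Condition (K), and let $A=C^*(X,\sigma)$. For each $\lambda\in\T$ there are unitaries $z_n\in1+A^\gamma$ with $z_naz_n^*\to\gamma_\lambda(a)$ for all $a\in A$.
\end{proposition}

\begin{proof}
Write $\lambda=e^{i\beta}$ with $0\le\beta<2\pi$. Fix $\eps>0$, a finite family $\Vv_0$ of sets $V$ for which $s_V$ is defined, and a finite family $\Vv$ of compact open sets containing $V$ and $\sigma(V)$ for all $V\in\Vv_0$. It suffices to find a unitary $z\in1+A^\gamma$ which commutes with $1_V$ for $V\in\Vv$ and satisfies $\|zs_Vz^*-\lambda s_V\|\le9\eps$ for $V\in\Vv_0$.

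Let $\Omega=\bigcup\Vv_0$ and $T=\sigma|_\Omega$. We set $f\circ T^j=0$ where $T^j$ is undefined. For locally constant, compactly supported real functions, write $f\sim g$ if $f-g=k-k\circ T$ modulo $2\pi\Z$ for another such function $k$. Note that $f\sim f\circ T$, and that $e^{ik}s_Ve^{-ik}=e^{i(k-k\circ T)}s_V$ for $V\in\Vv_0$.

Choose $M\ge2$ with $4\pi/M<\eps$, and let $\zeta_\theta$ be as in Lemma~\ref{lem:berg}. Choose $N\ge1$ so that $2\pi/N<\eps$ and $\|\zeta_\theta-\zeta_{\theta'}\|<\eps$ whenever $|\theta-\theta'|\le2\pi/N$. Put $n=N!$ and $P=\{x:T^nx=x\}$, a compact set.

\medskip
\emph{Step 1. If $W$ is compact open and $P\subseteq W\subseteq\Omega$, then $\beta1_{\Omega\setminus W}\sim f$ for some $f$ with $\|f\|<\eps$.}

We use a one-sided form of Krieger's marker lemma \cite{Kr}. Say that $x$ \emph{sees} a set $Y$ if $T^jx\in Y$ for some $1\le j\le N$, and call $Y$ \emph{wandering} if none of its points sees it. As $\Omega\setminus W$ contains no point of period at most $N$, it is a finite disjoint union of compact open wandering sets $Z_1,\dots,Z_r$. Put $Y_1=Z_1$. Given $Y_k$, let $Z'$ consist of the points of $Z_{k+1}$ which do not see $Y_k$, and let $Y_{k+1}$ consist of $Z'$ and the points of $Y_k$ which do not see $Z'$. By induction $Y=Y_r$ is compact open and wandering, and each point of $\Omega\setminus W$ enters $Y$ at some time $j\le rN$.

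Let $Z^{(j)}$ be the set of points of $\Omega\setminus W$ which first enter $Y$ at time $j$. Then
\[
\beta1_{\Omega\setminus W}\sim\sum_j\beta1_{Z^{(j)}}\circ T^{rN-j},
\]
and the right side is supported in the wandering set $T^{-rN}(Y)$. Reduce it modulo $2\pi$ to a function $g$ with values in $[0,2\pi)$, and take $f=\frac1N\sum_{j=0}^{N-1}g\circ T^j$. The summands have disjoint supports, so $\|f\|\le2\pi/N$.

\medskip
\emph{Step 2. Every neighbourhood of a periodic point $x$ contains a point $y\ne x$ with $\sigma^\ell y=\sigma^\ell x$ for some $\ell$.}

Let $p$ be the period. Let $H$ be the set of $c\in\Z/p\Z$ such that every neighbourhood of $x$ contains some $y\ne x$ with $\sigma^iy=x$ and $i\equiv c$. By Condition (K), $H$ is non-empty. Suppose that $y$ is such a point for $c$, and let $\tau$ be the local inverse of $\sigma^i$ with $\tau(x)=y$. If $y'$ is such a point for $c'$ and is close enough to $x$, then $\tau(y')$ is close to $y$ and serves for $c+c'$. So $H$ is closed under addition, and therefore contains $0$.

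\medskip
\emph{Step 3. Clusters.}

Choose an integer $L$ with $8M/L<\eps^2$, and put $m_0=N+MLn+1$. Fix a metric on $X$, and $\delta>0$ such that points at distance less than $\delta$ lie in the same members of $\Vv$. By compactness there is $\delta'>0$ with the following property. If $j\le m_0$, $T^jx$ is defined and $d(y,T^jx)<\delta'$, then there is a unique point $\tilde x$ with $T^j\tilde x=y$ and $d(T^i\tilde x,T^ix)<\delta$ for $0\le i\le j$. It depends continuously on $x$ and $y$, and we call it the \emph{pull-back of $y$ along $x$}.

Apply Step 2, with $\ell$ minimal, at each point of $P$, and use compactness. We obtain a partition of $P$ into finitely many compact $T$-invariant sets $P_r$, together with compact open sets $R_r$, integers $\ell_r\ge1$ and continuous maps $\kappa_r:R_r\to X$. Every $T$-orbit in $P_r$ meets $R_r$, and for $x\in R_r$
\[
d(\kappa_rx,x)<\delta',\qquad\sigma^{\ell_r}\kappa_rx=\sigma^{\ell_r}x,\qquad\sigma^{\ell_r-1}\kappa_rx\ne\sigma^{\ell_r-1}x .
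\]
The map $\sigma$ is injective on the compact set $P$, and hence on a neighbourhood of it. So we may choose disjoint compact open sets $O_r$, with $P_r\subseteq O_r\subseteq\Omega$, such that $\sigma$ is injective on $O=\bigcup O_r$ and each point of $O_r$ enters $R_r$ under $T$ at some time in $[0,n)$. Put $m=m_0+\max\ell_r$.

Call $x$ a \emph{centre of type $r$} if $T^jx\in O_r$ for $N\le j\le m$. Let $W$ be the set of $x$ for which there is an $r$ with $T^jx\in O_r$ for $0\le j\le m+1$. Then $W$ is compact open and $P\subseteq W\subseteq\Omega$. Put
\[
\rho=\frac\beta N\sum_{j=0}^{N-1}1_W\circ T^j .
\]
Then $\rho\sim\beta1_W$, and $|\rho(x)-\rho(Tx)|\le2\pi/N$ on $\Omega$. If $\rho(x)\ne0$, then $x$, $Tx$ and all the $T$-preimages of $x$ are centres of the same type.

For a centre $x$ of type $r$, let
\[
I(x)=\{j:N\le j\le m_0,\ T^jx\in R_r\}.
\]
This set meets every run of $n$ consecutive integers in $[N,m_0]$. For $j\in I(x)$ let $x_j$ be the pull-back of $\kappa_r(T^jx)$ along $x$. The \emph{cluster} of $x$ consists of $x$ and the points $x_j$. Its points lie in the same members of $\Vv$ and have the same image under $\sigma^m$.

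Since $\sigma$ is injective on $O$, the last time $i\le m$ at which $\sigma^ix_j\notin O$ is $i=j+\ell_r-1$. So the $x_j$ are distinct and none of them is a centre; in particular $\rho(x_j)=0$. It also follows that distinct centres have disjoint clusters. For suppose that $x_j=y_{j'}$, where $y$ is a centre. Then $\sigma^mx=\sigma^my$, so $T^Nx=T^Ny$ by injectivity on $O$. For $i<N$, the points $T^ix$ and $T^iy$ are within $\delta$ of $T^ix_j\in\Omega$, and so lie in a common member of $\Vv_0$. Working backwards gives $x=y$.

\medskip
\emph{Step 4. The unitary.}

Represent $A$ on $\ell^2(X)$, with $s_V\delta_{\sigma x}=\delta_x$ for $x\in V$. This representation is faithful on $A^\gamma$, which is the $C^*$-algebra of the tail equivalence relation. So it is isometric on elements which are homogeneous for $\gamma$.

Divide $[N+1,m_0-1]$ into consecutive runs $I_1,\dots,I_M$ of $Ln$ integers. For a centre $x$, let $Q_x:\mathbb C^{M+1}\to\ell^2(X)$ be the isometry whose columns are $\xi_0(x)=\delta_x$ and
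\[
\xi_k(x)=|I(x)\cap I_k|^{-1/2}\sum_{j\in I(x)\cap I_k}\omega^{-kj}\delta_{x_j}\qquad(1\le k\le M).
\]
Summing over all centres, put
\[
z'=1+\sum_xQ_x(\zeta_{\rho(x)}-1)Q_x^* .
\]
The matrix of $z'-1$ is a locally constant, compactly supported function on the tail equivalence relation. So $z'$ is a unitary in $1+A^\gamma$, and it commutes with $1_V$ for $V\in\Vv$.

Fix $V\in\Vv_0$ and write $s=s_V$. Consider a point $x\in V$ such that $\theta=\rho(x)$ or $\theta'=\rho(y)$ is non-zero, where $y=Tx$. Then $x$ and $y$ are centres of the same type. For $N<j\le m_0$ we have $j\in I(x)$ if and only if $j-1\in I(y)$, and in that case $s\delta_{y_{j-1}}=\delta_{x_j}$. So $s\xi_k(y)$ is $\omega^k$ times the vector defined like $\xi_k(x)$, but with $I_k+1$ in place of $I_k$. The two index sets have at least $L$ elements each, and their symmetric difference has at most two. Hence $\|s\xi_k(y)-\omega^k\xi_k(x)\|\le(8/L)^{1/2}$. Since $s\delta_y=\delta_x$ and $s^*sQ_y=Q_y$, we get
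\[
\|sQ_y-Q_x\Delta\|<\eps,\qquad\|Q_x^*s-\Delta Q_y^*\|<\eps .
\]

Now
\[
z's-e^{i\rho}sz'=(z'-1)s-(e^{i\rho}-1)s-e^{i\rho}s(z'-1)
\]
is the direct sum, over the points $x$ just considered, of the operators
\[
Q_x(\zeta_\theta-1)Q_x^*s-Q_x(\Gamma_\theta-1)Q_x^*s-e^{i\rho}sQ_y(\zeta_{\theta'}-1)Q_y^*,
\]
each of which acts from the cluster of $y$ to the cluster of $x$. As $e^{i\rho}Q_x=Q_x\Gamma_\theta$, this operator is within $6\eps$ of $Q_x(\zeta_\theta\Delta-\Gamma_\theta\Delta\zeta_{\theta'})Q_y^*$. The latter has norm at most $2\eps$, by Lemma~\ref{lem:berg} and the choice of $N$. Thus
\[
\|z's_Vz'^*-e^{i\rho}s_V\|\le8\eps .
\]

Finally, Step 1 gives $f$ and $k$ with $\|f\|<\eps$ and $\beta1_\Omega=\rho+f+k-k\circ T$ modulo $2\pi\Z$. The unitary $z=e^{ik}z'$ has the required properties.
\end{proof}

\begin{proposition}\label{prop:cross}
Let $\alpha$ be an automorphism of an AF algebra $\Ff$. Suppose that for each $\lambda\in\T$ there are unitaries $z_n\in M(\Ff)$ with $\alpha(z_n)=\lambda z_n$ and $\|z_nx-xz_n\|\to0$ for all $x\in\Ff$. Then $B=\Ff\rtimes_\alpha\Z$ has complexity rank at most one, and every projection of $B$ is equivalent to a direct sum of projections of $\Ff$.
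\end{proposition}

\begin{proof}
Let $u$ be the unitary implementing $\alpha$. It suffices to consider a finite set $S$ of finite sums $\sum x_ju^j$. Let $N$ be a large integer, exceeding all the $|j|$ which occur. Fix an irrational $t$ with $0<t<1/(10N)$, and let $\lambda=e^{2\pi it}$.

We first produce Rokhlin towers. Let $\mathcal Q$ be Kirchberg's central sequence algebra \cite{Kir}, that is, the quotient of $\Ff_\infty\cap\Ff'$ by the annihilator of $\Ff$. It is unital, and $\alpha$ acts on it. Write $\Ff$ as the closure of an increasing union of finite-dimensional algebras $\Ff_n$ with units $q_n$. After passing to a subsequence of $(z_n)$, the element $q_nz_nq_n$ is within $1/n$ of a unitary of the AF algebra $q_n\Ff q_n\cap\Ff_n'$. We may take this unitary to have finite spectrum, and write it as $e^{2\pi i\theta_n}$ with $0\le\theta_n\le q_n$. We obtain $\theta\in\mathcal Q$ with $0\le\theta\le1$ such that $z=e^{2\pi i\theta}$ satisfies $\alpha(z)=\lambda z$.

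Each $\alpha^j(\theta)$ commutes with $z$, and $g(z)\alpha^j(\theta)\in C^*(z)$ whenever $g\in C(\T)$ vanishes near $\lambda^{-j}$. The points $\lambda^{-j}$ are distinct, so a partition of unity shows that the $\alpha^j(\theta)$ commute with one another. Hence $b=\theta+t-\alpha(\theta)$ has spectrum in $\Z\cap[t-1,t+1]$, and is a projection. The $\alpha^j(b)$ generate a unital algebra $C(Y)$, where $Y\subseteq\{0,1\}^\Z$ is a shift space. Since
\[
\Bigl\|\sum_{j=0}^{l-1}\alpha^j(b)-lt\Bigr\|=\|\theta-\alpha^l(\theta)\|\le1\qquad(l\ge1),
\]
every orbit of $Y$ visits the support $Z_0$ of $b$, with gaps between $1/t-1$ and $1/t+1$. Multiplication gives an equivariant $*$-homomorphism $\Ff\otimes C(Y)\to\Ff_\infty$. It induces
\[
\Theta:B'=(\Ff\otimes C(Y))\rtimes\Z\to B_\infty,
\]
which restricts to the inclusion on $B$.

We now decompose $S$ inside $B'$, using the subalgebras of Putnam \cite{P}. For a clopen set $Z\subseteq Y$ meeting every orbit with bounded gaps, let $B_Z$ be generated by $\Ff\otimes C(Y)$ and $(\Ff\otimes C(Y\setminus Z))u$. The first return towers over $Z$ exhibit $B_Z$ as a finite direct sum of matrix algebras over algebras $\Ff\otimes C(Z')$, with $Z'\subseteq Z$ clopen. So $B_Z$ is AF, and its projections are equivalent to direct sums of projections of $\Ff\otimes C(Y)$.

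Let $Z_1$ be the translate of $Z_0$ by $\lfloor1/(2t)\rfloor$ steps. Let $d(y)$ be the distance from $y$ to $Z_0$ along its orbit, and put $h=\min(1,\max(0,d/N-1))$. Then $h$ is locally constant, it is $0$ within $N$ steps of $Z_0$, and it is $1$ within $N$ steps of $Z_1$. For $x=\sum x_ju^j\in S$ we therefore have
\[
hx\in B_{Z_0},\qquad(1-h)x\in B_{Z_1},\qquad h(1-h)x\in B_{Z_0\cup Z_1},
\]
and $\|hx-xh\|\le\frac1N\sum|j|\,\|x_j\|$. Choose a projection $e\in\Ff$ with $exe$ close to $x$ for $x\in S$; it commutes with $h$. Choose a large unital finite-dimensional subalgebra $\EE\subseteq eB_{Z_0\cup Z_1}e$ containing $he$. Then choose large finite-dimensional subalgebras $\CC\subseteq eB_{Z_0}e$ and $\DD\subseteq eB_{Z_1}e$ containing $\EE$. If $N$ was large enough, these data and $he$ satisfy Definition~\ref{def:cr} in $B'$ for $S$ and any prescribed $\eps$.

The restrictions of $\Theta$ to $\CC$ and $\DD$ lift to sequences of $*$-homomorphisms into $B$, and the lifts can be chosen to agree on $\EE$. Their $n$th terms, for large $n$, satisfy Definition~\ref{def:cr} in $B$. As $\Theta(\Ff\otimes C(Y))\subseteq\Ff_\infty$, every projection in the lifted algebras is equivalent in $B$ to a direct sum of projections of $\Ff$, again for large $n$.

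Use decompositions of this kind in Section~\ref{sec:cr}. A cut shows that any projection of $B$ is equivalent to the direct sum of a projection of $\CC_n$ and a projection of $\DD_n$, for large $n$. This proves the last statement.
\end{proof}

\begin{theorem}\label{thm:K}
For $A=C^*(X,\sigma)$ the following are equivalent:
\begin{itemize}
\item[(i)] $(X,\sigma)$ satisfies Condition (K);
\item[(ii)] $A\otimes\Kk$ has complexity rank at most one;
\item[(iii)] $A$ has real rank zero.
\end{itemize}
When they hold, every projection of $A\otimes\Kk$ is equivalent to a direct sum of projections $1_V\otimes e_{00}$.
\end{theorem}

\begin{proof}
Assume (i), and let $\Kk$ act on $\ell^2(\Z)$. By Takai duality, $A\otimes\Kk=\Ff\rtimes_\alpha\Z$. Here $\Ff$ is generated by the elements $1_V\otimes e_{jj}$ and $s_V\otimes e_{j,j-1}$, and $\alpha$ is conjugation by $1\otimes\sum_je_{j+1,j}$. The algebra $\Ff$ is that of the system $(x,j)\mapsto(\sigma x,j-1)$ on $X\times\Z$. Restricting the space and the map to compact open sets exhibits its groupoid as an increasing union of compact open principal subgroupoids. So $\Ff$ is AF, and its projections are equivalent to direct sums of projections $1_V\otimes e_{jj}$.

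Let $z_n$ be as in Proposition~\ref{prop:inner}. Then the unitaries $z_n\otimes\sum_j\lambda^{-j}e_{jj}$ satisfy the hypothesis of Proposition~\ref{prop:cross}. (This is the duality between approximate representability and the Rokhlin property; cf.\ \cite{I}.) Hence (ii) and the last statement hold.

By Lemma~\ref{lem:rr0}, (ii) implies (iii). If a periodic point is isolated in its orbit, then that orbit is discrete and locally closed, and it gives a subquotient of $A$ which is Morita equivalent to $C(\T)$. So (iii) implies (i); cf.\ \cite{CK}.
\end{proof}

\section{$K$-theory}\label{sec:K}

The next theorem is a non-stable form of the $K$-theory formula of \cite{BCP}.

\begin{theorem}\label{thm:formula}
Suppose that $(X,\sigma)$ satisfies Condition (K), and let $A=C^*(X,\sigma)$. Then there is an equivalence between $\Pi(A\otimes\Kk)$ and $\Pi(X,\sigma)$ under which $1_V\otimes e_{00}$ corresponds to the function $1_V$.
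\end{theorem}

\begin{proof}
Let $\Pi_0$ be the full subgroupoid of $\Pi(A\otimes\Kk)$ on the sums of projections $1_V\otimes e_{00}$. By Theorem~\ref{thm:K} its inclusion is an equivalence. We define a functor $\ind:\Pi_0\to\Pi(X,\sigma)$. It sends $p=\bigoplus1_{V_i}\otimes e_{00}$ to $f=\sum1_{V_i}$, so it is surjective on objects. Note that $p$ generates the ideal corresponding to $U_f$.

Let $[v]:p\to q$ be a morphism, where $q$ is sent to $g$. Then $p$ and $q$ generate the same ideal, so $U_f=U_g$. Call this set $U$, and let
\[
0\to J_U\to\mathcal T_U\to C^*(U,\sigma)\to0
\]
be the extension \eqref{eq:toep} for $(U,\sigma)$. Both $p$ and $q$ are matrices over $C_0(U)\subseteq\mathcal T_U$, and $v$ is an equivalence between their images in the quotient. So the triple $(p,q,v)$ defines an element of the relative $K_0$-group, which by excision is
\[
K_0(J_U)=C_c(U\cap\dom\sigma,\Z).
\]
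Call this element $\ind[v]$. We use the standard properties of relative $K$-theory (see \cite[Chapter 4]{HR}). The element $\ind[v]$ depends only on the homotopy class of $v$, vanishes on permutation matrices, is natural in $U$, and is additive under composition and direct sum. Its image in $K_0(\mathcal T_U)$ is $[p]-[q]$; that is, $(1-\sigma_*)\ind[v]=f-g$. So $\ind$ is an additive functor.

On $\Aut(p)$, the functor is, up to sign, the natural map to $K_1(C^*(U,\sigma))$ followed by the index map of the extension. The first map is bijective by Corollary~\ref{cor:pi}. The second is a bijection onto the kernel of $1-\sigma_*$ on $C_c(U\cap\dom\sigma,\Z)$, which is $\Aut(f)$.

Finally, suppose that there is a morphism from $f$ to $g$. Then $p$ and $q$ generate the same ideal and have the same class in its $K_0$-group, which is the cokernel of $1-\sigma_*$ on $U_f$. So $p\cong q$ by Corollary~\ref{cor:pi}. Hence $\ind$ is fully faithful.
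\end{proof}

\begin{theorem}\label{thm:main}
Let $A$ and $A'$ be the $C^*$-algebras of two labelled spaces, with systems $(X,\sigma)$ and $(X',\sigma')$, or more generally the $C^*$-algebras of any two systems. Suppose that both have real rank zero or, equivalently, that both systems satisfy Condition (K).
\begin{itemize}
\item[(i)] $A\otimes\Kk\cong A'\otimes\Kk$ if and only if $\Pi(X,\sigma)$ and $\Pi(X',\sigma')$ are equivalent.
\item[(ii)] If $A$ and $A'$ are unital, then $A\cong A'$ if and only if there is an equivalence which takes $1_X$ to an object isomorphic to $1_{X'}$.
\end{itemize}
\end{theorem}

\begin{proof}
Combine Theorems~\ref{thm:class}, \ref{thm:K} and~\ref{thm:formula}.
\end{proof}

When $K_1$ vanishes, the invariant takes the same form as in Elliott's theorem for AF algebras.

\begin{corollary}
Let $A$ and $A'$ be as in Theorem~\ref{thm:main}, with $K_1(A)=K_1(A')=0$. Then $A$ and $A'$ are stably isomorphic if and only if $V(A)\cong V(A')$. If they are unital, they are isomorphic if and only if there is such an isomorphism preserving the class of the unit.
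\end{corollary}

\begin{proof}
The maps $1-\sigma_*$ and $1-\sigma'_*$ are injective, so all automorphism groups in the two groupoids are trivial. Each groupoid is therefore equivalent to its monoid of isomorphism classes.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection*{Example 1 -- Homeomorphisms of the Cantor set}

Let $T$ be a homeomorphism of the Cantor set $X$. Take $X$ as the set of vertices, draw an edge from each $x$ to $Tx$, give all edges the same label, and let $\mathcal B$ consist of the clopen sets. The $C^*$-algebra of this labelled space is $C(X)\rtimes_T\Z$. A periodic orbit is finite, so Condition (K) holds exactly when $T$ has no periodic points. A morphism from $f$ to $g$ in $\Pi(X,T)$ is a way of writing $f-g=k-k\circ T^{-1}$ with $k$ supported in $U_f=U_g$.

\begin{corollary}
Let $T$ and $T'$ be homeomorphisms of the Cantor set $X$ without periodic points. Then $C(X)\rtimes_T\Z\cong C(X)\rtimes_{T'}\Z$ if and only if there is an equivalence $\Pi(X,T)\to\Pi(X,T')$ which preserves the isomorphism class of $1_X$.
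\end{corollary}

If $T$ is minimal, the monoid of isomorphism classes is the positive cone of the dimension group used in \cite{GPS}, and each non-zero object has automorphism group $\Z$. The corollary allows any number of minimal subsets, and it includes crossed products which are not stably finite.

\subsection*{Example 2 -- Algebras of shift spaces}

Let $\mathsf X$ be a one-sided shift space over a finite alphabet. By \cite[Section 5]{BCP}, Carlsen's algebra $C^*(\mathsf X)$ is a unital labelled graph algebra. The label sequence of a periodic point of its system is a periodic point of $\mathsf X$. So if $\mathsf X$ has no periodic points, then Condition (K) holds. Theorem~\ref{thm:main}(ii) therefore classifies the algebras $C^*(\mathsf X)$ for all such $\mathsf X$, as well as for all other shift spaces whose systems satisfy Condition (K).

\subsection*{Example 3 -- Graph algebras and Kirchberg algebras}

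Graph algebras, ultragraph algebras and Exel-Laca algebras are labelled graph algebras \cite{BP}. So the separable ones of real rank zero are classified up to stable isomorphism by Theorem~\ref{thm:main}(i), whatever their ideal lattices. Theorem~\ref{thm:class} also reaches beyond labelled graphs. Jaime and Willett \cite{JW} showed that a unital UCT Kirchberg algebra has complexity rank one exactly when its $K_1$-group is torsion-free, whereas the $K_1$-group of a separable labelled graph algebra is always free.

\end{document}
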